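\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}

\title[Carleman Linearization of Singular Particle Systems]{Carleman Linearization of Singular Particle Systems: Optimal correlation estimates, expansions to all orders, and uniformity in time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use energy estimates for the Carleman linearization of parabolic equations to bound the correlations of $N$ Brownian particles with singular mean-field interactions. The force may have a singularity of order $|x|^{-1}$ and any strength, subject to a one-sided condition on its divergence. We prove that, for every $m$, the $m$-particle correlation function is of order $N^{1-m}$ in $L^2$ on every bounded time interval, and that it has a complete asymptotic expansion in powers of $1/N$. Previous estimates of this order required a bounded force. Our assumptions cover the viscous vortex model and the two-dimensional Coulomb gas at every positive temperature. For divergence-free forces, including the vortex model, all estimates hold uniformly in time.
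\end{abstract}

\maketitle

\section{Introduction}
Mean-field theory replaces a system of $N$ weakly interacting particles by one nonlinear equation for their density. The error of this approximation is encoded in the correlation functions $G_m$, $m \ge 2$, which measure the part of the joint law of $m$ particles that is not explained by smaller groups. Kinetic theory, going back to Bogolyubov, is built on the prediction
\begin{equation}
\label{eq:Prediction}
    G_m = \mathcal{O}(N^{1-m}) \quad \text{for every } m.
\end{equation}
This scaling, often called the optimal \textit{size of chaos}, is what allows one to close the hierarchy of correlations at any order and to compute corrections to the mean-field equation.

For regular interactions, \eqref{eq:Prediction} is well understood. Estimates of this type were obtained in \cite{PPS} for a class of models with bounded interactions and in \cite{Due} for Newtonian particles with smooth forces. For Brownian particles with bounded forces, Hess-Childs and Rowan \cite{HCR} constructed the expansion of the marginals in $L^2$ to all orders in $1/N$. Results that are uniform in time are given in \cite{BD,Xie} for smooth or bounded forces under smallness or stability conditions.

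Much less is known for singular forces, such as the Biot--Savart force between point vortices and the planar Coulomb force. Both are of size $|x|^{-1}$ and fail to be square integrable. Their mean-field limits have been established, with rates and uniformly in time \cite{FHM,JW,BJW,GLM}, and Gaussian fluctuations for vortices were derived in \cite{WZZ}. Building on \cite{Lacker}, Wang \cite{Wang} proved that the marginals of the vortex model converge at the rate $1/N$ if the viscosity is large or the time is short. He attributes the restriction on time to the lack of sufficiently strong a priori bounds. These works do not give \eqref{eq:Prediction} for general $m$. That question was taken up by Duerinckx and Jabin \cite{DJ}, who bound all correlations for square-integrable forces, but reach the order $N^{1-m}$ only for bounded ones. To the best of our knowledge, \eqref{eq:Prediction} has remained open for the vortex model and the Coulomb gas, even at high temperature.

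In this paper, we prove \eqref{eq:Prediction} for a class of forces that contains both models, with no restriction on the temperature or on the length of the time interval. In fact, we obtain the complete expansion
\[
    G_m \sim N^{1-m}\left(g_m^{[0]} + N^{-1} g_m^{[1]} + N^{-2} g_m^{[2]} + \cdots\right) \quad\text{in } L^2,
\]
which is uniform in time for divergence-free forces. The main tool comes from the analysis of the Carleman linearization by Heinzelreiter and Pearson \cite{HP}, which develops an estimate of Fursikov \cite{Fur}. They lift a quadratic parabolic equation to tensor powers and bound the coupling between adjacent levels by the dissipation, with a constant independent of the level. A truncation at level $L$ then causes an error that is exponentially small in $L$, provided the data are small. We apply this idea to the BBGKY hierarchy with $L$ of order $\log N$. In place of small data, we use an a priori bound on the marginals, which follows from a mixed norm whose outer exponent is close to one.

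The paper is organized as follows. Section~\ref{sec:Setting} introduces the particle system and the assumptions. Section~\ref{sec:Carleman} explains informally how the hierarchy is related to the Carleman linearization. Section~\ref{sec:Bounds} provides the operator estimates, the a priori bound, and a formal solution of the hierarchy. The main results, Theorems~\ref{thm:Finite} and \ref{thm:Uniform}, are proved in Section~\ref{sec:Convergence}, where we also discuss their scope and give examples. Section~\ref{sec:Conclusion} lists open questions, and the appendices contain the remaining proofs.

\section{Particle Systems with Singular Forces}
\label{sec:Setting}

Let $d \ge 2$ and $\T^d = \mathbb{R}^d/\mathbb{Z}^d$, and let $|x|$ denote the distance to the origin. We consider
\begin{equation}
\label{eq:Particles}
    \mathrm{d}X_i = \frac{1}{N}\sum_{j \neq i} K(X_i - X_j) \dd t + \sqrt{2} \dd W_i, \qquad i = 1, \dots, N,
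\end{equation}
with independent Brownian motions $W_i$. The initial positions are independent of these and of each other, and have a common probability density $f_0 \in H^1(\T^d)$. Any other positive temperature is reduced to this case by rescaling time and $K$.

\subsection{Assumptions on the Force}
We assume that there are constants $c_K, \lambda \ge 0$ such that
\begin{equation}
\tag{A1}\label{A1}
    |K(x)| \le c_K |x|^{-1} \quad \text{for a.e. } x \in \T^d,
\end{equation}
and
\begin{equation}
\tag{A2}\label{A2}
    -\langle \Div K, \phi^2 \rangle \le \tfrac12 \|\nabla \phi\|_{L^2}^2 + \lambda \|\phi\|_{L^2}^2 \quad \text{for all } \phi \in C^\infty(\T^d).
\end{equation}
For estimates that are uniform in time, we strengthen \eqref{A2} to
\begin{equation}
\tag{A3}\label{A3}
    \Div K = 0 \quad\text{and}\quad \int_{\T^d} K \dd x = 0.
\end{equation}
Convolution with the heat kernel preserves these assumptions, up to a dimensional factor in $c_K$. As in \cite{Wang}, the law $F_N(t)$ of \eqref{eq:Particles} is understood as any weak limit of the laws obtained by mollifying $K$ and $f_0$. If the particles do not collide and $K$ is smooth away from the origin, this is the law of the strong solution.

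\subsection{Mean-Field Equation}
The limit of \eqref{eq:Particles} is
\begin{equation}
\label{eq:MeanField}
    \partial_t f - \Delta f + \Div\big(f\, (K * f)\big) = 0, \qquad f(0) = f_0.
\end{equation}

\begin{lemma}
\label{lem:MeanField}
Let $K$ fulfill \eqref{A1} and \eqref{A2}, and let $s \in [1/4, 1)$. Then, \eqref{eq:MeanField} has a unique solution $f \in C([0,\infty); H^s)$. If \eqref{A3} holds, then $\|f(t) - 1\|_{H^s} \to 0$ as $t \to \infty$.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:Lemmas}.
\end{proof}

\subsection{Correlation Functions}
Let $F_k$ be the density of $(X_1, \dots, X_k)$. The correlation functions $G_m$ are defined recursively by
\begin{equation}
\label{eq:Cluster}
    F_k(x_1, \dots, x_k) = \sum_{\pi} \prod_{I \in \pi} G_{|I|}(x_I),
\end{equation}
where $\pi$ runs over the partitions of $\{1, \dots, k\}$. Thus, $G_1 = F_1$ and $G_2 = F_2 - F_1 \otimes F_1$. In general, $G_m$ is a fixed linear combination of tensor products of $F_1, \dots, F_m$. We do not indicate the dependence of these functions on $N$.

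\section{The Hierarchy as a Carleman Linearization}
\label{sec:Carleman}
This section is informal. For functions $g$ of $k$ variables and $h$ of $k+1$ variables, set
\[
    S^{(ij)} g = \Div_{x_i}\big(K(x_i - x_j)\, g\big), \qquad
    B^{(i)} h = \Div_{x_i} \int_{\T^d} K(x_i - y)\, h(x_1, \dots, x_k, y) \dd y,
\]
and define $S_k = \sum_{i \neq j} S^{(ij)}$ and $B_k = \sum_i B^{(i)}$, with all indices in $\{1, \dots, k\}$. With $\eps = 1/N$, the marginals solve the BBGKY hierarchy
\begin{equation}
\tag{H}\label{eq:Hierarchy}
    \partial_t F_k - \Delta F_k + B_k F_{k+1} = -\eps \left(S_k F_k - k B_k F_{k+1}\right), \qquad F_k(0) = f_0^{\otimes k}.
\end{equation}
For $\eps = 0$, this is the Carleman linearization of \eqref{eq:MeanField}, which is solved by $f^{\otimes k}$.

For $\eps \neq 0$, we solve \eqref{eq:Hierarchy} by a formal power series in $\eps$. Its correlations obey \eqref{eq:Prediction} by construction, and its partial sum of order $R$ leaves a residual of order $N^{-R-1}$. We compare this partial sum with the true marginals by a weighted energy estimate on the first $L$ levels. Since the data are large, the resulting stability estimate is only of H\"older type, with an exponent that decreases in time. However, this exponent does not depend on $R$, so the loss can be compensated by increasing $R$.

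\section{Bounds on the Hierarchy}
\label{sec:Bounds}
Throughout, $K$ fulfills \eqref{A1} and \eqref{A2}. Constants may depend on $d$, $c_K$, $\lambda$, $f_0$, and the time horizon $T$, but not on $N$. They do not depend on the level $k$ unless it is declared fixed.

\subsection{Function Spaces}
On $(\T^d)^k$, define the Kronecker sum and the norms
\[
    A_k = \sum_{i=1}^k (1 - \Delta_{x_i}), \qquad \|g\|_s = \|A_k^{s/2} g\|_{L^2}, \quad s \in \mathbb{R},
\]
and denote the corresponding Sobolev spaces by $H^s$. We have $A_k \ge k$, the interpolation inequalities between these norms hold with constant one, and $\|g \otimes h\|_s \le 2\|g\|_s \|h\|_s$ for $s \in [0,1]$.

\subsection{Properties of $S_k$ and $B_k$}
The source term $S_2(f \otimes f)$ need not belong to $H^{-1}$; for the Coulomb force, it contains a measure on the diagonal. We therefore carry out the energy estimates in the Gelfand triple $(H^{1/2}, H^{-1/2}, H^{-3/2})$. The second part of the next lemma is the counterpart, in this triple, of the bound on $B_k$ in \cite{Fur,HP}.

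\begin{lemma}
\label{lem:Operators}
For $s \in (0,1)$, it holds that
\begin{equation}
\label{eq:Elementary}
    \|S^{(ij)} g\|_{s-2} \le C_s \|g\|_s, \qquad \|B^{(i)} h\|_{-1} \le C \|h\|_{1/4}.
\end{equation}
If $h$ is symmetric, then
\begin{equation}
\label{eq:Bk}
    \|B_k h\|_{-3/2}^2 \le c_B\, k^{1/4} \|h\|_{1/4}^2 \le c_B \|h\|_{1/2}^2,
\end{equation}
and, for every $\delta > 0$,
\begin{equation}
\label{eq:BkSmall}
    \|B_k h\|_{-3/2}^2 \le \delta \|h\|_{1/2}^2 + C_\delta\, k \|h\|_{-1/2}^2.
\end{equation}
None of the constants depends on $k$.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:Lemmas}.
\end{proof}

\subsection{A Priori Bounds on the Marginals}
In the Carleman linearization of a single solution, the first neglected level is a tensor power, so its norm grows at most exponentially in the level. We need the same property for $F_k$. On short time intervals, such bounds are due to Bresch, Jabin, and Soler \cite{BJS}. To reach arbitrary times, we measure $F_N$ in $L^2$ with respect to $k$ particles and in $L^p$ with respect to the others. The action of the first group on the second is weak, which allows us to take $p - 1$ of order $k/N$. Isolating a small group of particles is also the idea behind the partial Girsanov transform of \cite{JTT}, and the use of the logarithmic Sobolev inequality below follows \cite{Gross}.

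\begin{proposition}
\label{prop:Apriori}
There is a constant $c_1 \ge 2$ with the following property. For every $T < \infty$, there exists $M \ge 1$ such that
\[
    \sup_{t \le T} \|F_k(t)\|_0^2 + \int_0^T \|F_k\|_1^2 \dd t \le M^k \quad\text{for all } k \le N/c_1.
\]
If \eqref{A3} holds, then there are $C, c, M > 0$ such that, for all $t \ge 0$ and $k \le N/c_1$,
\begin{equation}
\label{eq:AprioriUniform}
    \|F_k(t)\|_0^2 \le \exp(C k e^{-ct}), \qquad \int_t^{t+1} \|F_k\|_1^2 \dd t' \le M^k.
\end{equation}
Moreover, \eqref{eq:Hierarchy} holds in $L^2(0,T;H^{-5/4})$ for $k + 1 \le N/c_1$.
\end{proposition}

\begin{proof}
Assume first that $K$ and $f_0$ are mollified, so that $F_N$ is smooth and positive. Denote the first $k$ variables by $x$ and the others by $y$, and write
\[
    F_N(x,y) = u(y)\, \psi(x,y), \qquad u(y) = \|F_N(\cdot, y)\|_{L^2_x}.
\]
In this proof, $\|\cdot\|$ is the norm of $L^2_x$, so that $\|\psi\| = 1$. Let $b$ be the drift of the $x$-particles. Split the drift of the $y$-particles into the part $b'(y)$ that they generate themselves and the part $b''$ with components $b''_j = N^{-1}\sum_{i \le k} K(y_j - x_i)$. Set $\bar b(y) = \int \psi^2 b'' \dd x$.

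We multiply the Fokker--Planck equation by $F_N$ and integrate in $x$. Using $\int \psi \nabla_y \psi \dd x = 0$ and $\Div \bar b = \int (2\psi\, b'' \cdot \nabla_y \psi + \psi^2 \Div_y b'') \dd x$, we obtain
\begin{align*}
    u\, \partial_t u = {}& u \Delta u - u^2 \left(\|\nabla_x \psi\|^2 + \|\nabla_y \psi\|^2\right) - u \Div(b' u) \\
    &- u \nabla u \cdot \bar b - \tfrac12 u^2 \Div \bar b - \tfrac12 u^2 \int \psi^2 \left(\Div_x b + \Div_y b''\right) \dd x.
\end{align*}
For $p \in (1,2]$, define
\[
    \mathcal{U} = \int u^p \dd y, \qquad \mathcal{X} = \int u^p \|\nabla_x \psi\|^2 \dd y, \qquad \mathcal{Y} = \int u^{p-2} |\nabla u|^2 \dd y.
\]
Multiplying by $u^{p-2}$, integrating in $y$, and discarding the term with $\nabla_y\psi$ gives
\begin{align*}
    \frac1p \mathcal{U}' + \mathcal{X} + (p-1) \mathcal{Y} \le {}& -\frac12 \iint u^p \psi^2 \left(\Div_x b + \Div_y b''\right) - \frac{p-1}{p} \int u^p \Div b' \\
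    &- \left(1 - \frac p2\right) \int u^{p-1} \nabla u \cdot \bar b.
\end{align*}
By \eqref{A2}, applied to $\psi$ in each variable $x_i$, the first term on the right is at most $\mathcal{X}/2 + \lambda k\, \mathcal{U}$. By \eqref{A2}, applied to $u^{p/2}$ in each variable $y_j$, the second is at most $(p-1)(\mathcal{Y}/4 + \lambda N \mathcal{U})$.

For the third term, Hardy's inequality \eqref{eq:Hardy} with $\sigma = 1/2$ and interpolation yield
\begin{equation}
\label{eq:Uncertainty}
    \left|\int \psi^2 K(y_j - x_i) \dd x\right| \le C \left(1 + \|\nabla_{x_i} \psi\|^2\right)^{1/2}.
\end{equation}
Hence, by the Cauchy--Schwarz inequality,
\[
    |\bar b|^2 \le c_1 \frac{k}{N} \left(k + \|\nabla_x \psi\|^2\right),
\]
which defines $c_1$. We choose $p = 1 + c_1 k/N$. Then, the third term is at most
\[
    \frac{p-1}{4} \mathcal{Y} + \frac{1}{4(p-1)} \int u^p |\bar b|^2 \dd y \le \frac{p-1}{4} \mathcal{Y} + \frac14 \left(\mathcal{X} + k\, \mathcal{U}\right).
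\]
Altogether, with $c_2 = 1/4 + \lambda(1 + c_1)$,
\begin{equation}
\label{eq:MixedNorm}
    \frac1p \mathcal{U}' + \frac14 \mathcal{X} + \frac{p-1}{2} \mathcal{Y} \le c_2 k\, \mathcal{U}.
\end{equation}
Since $\|f_0\|_{L^1} = 1$, interpolation shows that
\[
    \mathcal{U}(0)^{1/p} = \|f_0\|_{L^2}^k \|f_0\|_{L^p}^{N-k} \le \|f_0\|_{L^2}^{(1 + 2c_1)k}.
\]
Finally, Minkowski's and H\"older's inequalities give
\[
    \|F_k\|_{0} \le \int u \dd y \le \mathcal{U}^{1/p}, \qquad
    \|\nabla F_k\|_0^2 \le \left(\int u \|\nabla_x \psi\| \dd y\right)^2 \le \mathcal{U}^{2/p - 1} \mathcal{X}.
\]
The first claim now follows from \eqref{eq:MixedNorm} and Gronwall's inequality.

Assume next that \eqref{A3} holds. Write $\psi = \psi_0 + \psi_1$, where $\psi_0$ is the average of $\psi$ over $x_i$. The term $\psi_0^2$ does not contribute to the integral in \eqref{eq:Uncertainty}, since $K$ has mean zero. By \eqref{eq:Hardy}, the bound $K \in H^{-1/4}$ from Appendix~\ref{app:Lemmas}, and Poincar\'e's inequality, the terms $\psi_1^2$ and $2\psi_0\psi_1$ each contribute at most $C\|\nabla_{x_i}\psi\|$. Thus, after enlarging $c_1$, \eqref{eq:MixedNorm} holds with $c_2 = 0$.

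Let $\mu = u^p/\mathcal{U}$. Jensen's inequality for the probability density $\mu\psi^2$ gives
\[
    0 = \log \iint F_N \ge \iint \mu \psi^2 \log \frac{u\psi}{\mu\psi^2}
    = \frac{\log \mathcal{U}}{p} - \frac{p-1}{p} \int \mu \log \mu - \frac12 \iint \mu \psi^2 \log \psi^2.
\]
The logarithmic Sobolev inequality on the torus has a constant independent of the dimension. Applying it to $\mu$ and to $\psi^2$, we find $\log \mathcal{U} \le C(\mathcal{X} + (p-1)\mathcal{Y})/\mathcal{U}$. Therefore, \eqref{eq:MixedNorm} implies $(\log \mathcal{U})' \le -c \log \mathcal{U}$, and \eqref{eq:AprioriUniform} follows.

All bounds are uniform in the mollification and pass to weak limits. The mollified forces converge in $H^{-1/4}$ and the marginals converge weakly in $L^2(0,T;H^1)$, so the limit solves \eqref{eq:Hierarchy} in the sense of distributions. By \eqref{eq:Elementary}, the equation holds in the stated space.
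\end{proof}

\subsection{Formal Solution}
For bounded forces, the following construction is that of \cite{HCR}. We have to check that no order of the expansion becomes too singular.

\begin{proposition}
\label{prop:Formal}
There are symmetric functions $g_m^{[r]}$ of $m$ variables, for $m \ge 1$ and $r \ge 0$, that belong to $C([0,\infty);H^s)$ for all $s < 1$ and have the following property. We have $g_1^{[0]} = f$, and the formal power series
\begin{equation}
\label{eq:FormalSeries}
    \sum_{r \ge 0} \eps^r F_k^{[r]} := \sum_\pi \prod_{I \in \pi} \Big(\eps^{|I|-1} \sum_{r \ge 0} \eps^r g_{|I|}^{[r]}(x_I)\Big)
\end{equation}
solve \eqref{eq:Hierarchy} for all $k \ge 1$. If \eqref{A3} holds, each $g_m^{[r]}$ is bounded in $H^s$ uniformly in time.
\end{proposition}
\begin{proof}
See Appendix~\ref{app:Formal}.
\end{proof}

\section{Convergence of the Expansion}
\label{sec:Convergence}
For $R \in \mathbb{N}$, define
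\[
    \widetilde F_k = \sum_{r \le R} \eps^r F_k^{[r]}, \qquad E_k = F_k - \widetilde F_k.
\]
The error vanishes initially and fulfills
\begin{equation}
\label{eq:Error}
    \partial_t E_k - \Delta E_k + \eps S_k E_k + (1 - k\eps) B_k E_{k+1} = \rho_k,
\end{equation}
where $\rho_k = -\eps^{R+1} \big(S_k F_k^{[R]} - k B_k F_{k+1}^{[R]}\big)$.

In each term of $F_k^{[r]}$, the factors other than $f$ involve at most $2r$ variables, and there are at most $C_r k^{2r}$ terms. Together with Lemma~\ref{lem:Operators} and Proposition~\ref{prop:Apriori}, this shows that, for $k + 1 \le N/c_1$,
\begin{equation}
\label{eq:Rough}
    \sup_{t \le T} \|E_k\|_0^2 + \int_0^T \|E_k\|_{3/4}^2 \dd t \le C_R M^k, \qquad
    \sup_{t \le T} \|\rho_k\|_{-5/4}^2 \le C_R N^{-2R-2} M^k.
\end{equation}
Here, $M$ has been enlarged, but it is \textit{independent of $R$}. Under \eqref{A3}, these bounds hold on every time interval of unit length, with the same constants.

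\subsection{Bounded Time Intervals}

\begin{proposition}
\label{prop:Stability}
Let $T < \infty$ and $a > 0$. For every sufficiently large $R$, and for $N$ large depending on $R$, it holds that
\[
    \sup_{t \le T} \|E_k(t)\|_{-1/2}^2 + \int_0^T \|E_k\|_{1/2}^2 \dd t \le N^{-a} \quad\text{for all } k \le a \log N.
\]
\end{proposition}

\begin{proof}
Set $e_k = \|E_k\|_{-1/2}^2$, $d_k = \|E_k\|_{1/2}^2$, and $\theta = (eM)^{-1}$. We only use levels $k \le L$ with $L \le (2R+2)\log N$. For large $N$, \eqref{eq:Elementary} then gives $\eps\|S_k E_k\|_{-3/2} \le C\eps k^2 d_k^{1/2} \le d_k^{1/2}/4$. Testing \eqref{eq:Error} with $E_k$ in $H^{-1/2}$ and using $-\Delta = A_k - k$, we obtain
\[
    e_k' + d_k \le 2k e_k + 4\|B_k E_{k+1}\|_{-3/2}^2 + 4\|\rho_k\|_{-3/2}^2.
\]
For $k < L$, we apply \eqref{eq:BkSmall} with $\delta = \theta/8$, and for $k = L$, we apply \eqref{eq:Bk}. With
\[
    \mathcal{E}_L = \sum_{k \le L} \theta^k e_k, \qquad \mathcal{D}_L = \sum_{k \le L} \theta^k d_k,
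\]
summation leads to
\[
    \mathcal{E}_L' + \tfrac12 \mathcal{D}_L \le c_3 L\, \mathcal{E}_L + 4 c_B \theta^L d_{L+1} + C_R N^{-2R-2},
\]
where $c_3$ is independent of $R$ and $L$. By \eqref{eq:Rough} and the restriction on $L$, the time integral of the last two terms is at most $C_R e^{-L}$.

Let $\tau = 1/(2c_3)$. For $0 \le t_0 \le t \le \min(t_0 + \tau, T)$, Gronwall's inequality yields
\begin{equation}
\label{eq:Step}
    \mathcal{E}_L(t) + \frac12 \int_{t_0}^t \mathcal{D}_L \dd t' \le e^{L/2} \left(\mathcal{E}_L(t_0) + C_R e^{-L}\right).
\end{equation}
Define
\[
    J = \lceil T/\tau \rceil, \qquad \ell = \big\lceil (1 + a + a\log(eM)) \log N \big\rceil, \qquad L_j = 2^{J-j}\ell \quad (0 \le j \le J).
\]
Neither $J$ nor $\ell$ depends on $R$, so $L_0 \le (2R+2)\log N$ once $R$ is large. We apply \eqref{eq:Step} with $t_0 = j\tau$ and $L = L_j$. Since $\mathcal{E}_{L_0}(0) = 0$ and $\mathcal{E}_{L_{j+1}} \le \mathcal{E}_{L_j}$, induction on $j$ shows that the left-hand side is at most $C_R e^{-L_{j+1}}$ on the $j$-th interval. Consequently,
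\[
    \sup_{t \le T} \mathcal{E}_\ell(t) + \int_0^T \mathcal{D}_\ell \dd t \le C_R e^{-\ell}.
\]
For $k \le a\log N$, we have $\theta^{-k} e^{-\ell} \le N^{-a-1}$, which proves the claim.
\end{proof}

This gives the first main result.

\begin{theorem}[Size of the correlations]
\label{thm:Finite}
Let $K$ fulfill \eqref{A1} and \eqref{A2}, let $f_0 \in H^1(\T^d)$ be a probability density, and let $T < \infty$. For all integers $m \ge 1$ and $n \ge 0$, there are constants $C$ and $N_0$ such that
\begin{equation}
\label{eq:Main}
    \sup_{0 \le t \le T} \Big\| G_m(t) - \sum_{0 \le r < n} N^{1-m-r} g_m^{[r]}(t) \Big\|_{L^2} \le C N^{1-m-n} \quad\text{for all } N \ge N_0.
\end{equation}
In particular, $\sup_{t \le T}\|G_m(t)\|_{L^2} \le C N^{1-m}$.
\end{theorem}

\begin{proof}
We apply Proposition~\ref{prop:Stability} with $a = 4(m+n)$ and some $R \ge a$. Fix $k \le m$; in this proof, constants may depend on $k$ and $R$. The first step is to pass from $H^{-1/2}$ to $L^2$.

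Consider $\mathcal{L} = A_k + \eps S_k$ on $H^{-5/4}$, with domain $H^{3/4}$. By \eqref{eq:Elementary}, we have $\|\eps S_k g\|_{-5/4} \le C\eps\|A_k g\|_{-5/4}$. A Neumann series for the resolvent shows that, for large $N$, the operator $-\mathcal{L}$ generates an analytic semigroup with bounds independent of $N$; cf.\ \cite[Section~3.2]{Pazy}. Since $A_k \ge 1$, interpolation between $H^{-5/4}$ and $H^{3/4}$ gives
\[
    \|e^{-t\mathcal{L}} g\|_0 \le C t^{-5/8} e^{-t/2} \|g\|_{-5/4}.
\]
Duhamel's formula for \eqref{eq:Error} and the bound \eqref{eq:Elementary} imply
\begin{equation}
\label{eq:Duhamel}
    \|E_k(t)\|_0 \le C \int_0^t \frac{e^{-(t-t')/2}}{(t-t')^{5/8}} \left(\|E_k\|_{-1/2} + \|E_{k+1}\|_{1/4} + \|\rho_k\|_{-5/4}\right) \dd t'.
\end{equation}
The kernel belongs to $L^{4/3}$. Moreover, $\|E_{k+1}\|_{1/4}^4 \le \|E_{k+1}\|_0^2 \|E_{k+1}\|_{1/2}^2$, and the time integral of this expression is at most $CN^{-a}$ by \eqref{eq:Rough} and Proposition~\ref{prop:Stability}. Hence,
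\begin{equation}
\label{eq:Marginals}
    \sup_{t \le T} \|F_k(t) - \widetilde F_k(t)\|_{L^2} \le C N^{-a/4}.
\end{equation}

Let $\widetilde G_m$ be obtained from $\widetilde F_1, \dots, \widetilde F_m$ through \eqref{eq:Cluster}. The $L^2$-norm is multiplicative on tensor products, so \eqref{eq:Marginals} gives $\|G_m - \widetilde G_m\|_{L^2} \le CN^{-m-n}$. Finally, $\widetilde G_m$ is a polynomial in $\eps$ with bounded coefficients in $L^2$. By \eqref{eq:FormalSeries}, it agrees with $\eps^{m-1}\sum_r \eps^r g_m^{[r]}$ modulo $\eps^{R+1}$. This proves \eqref{eq:Main}.
\end{proof}

\subsection{Unbounded Time Intervals}
Under \eqref{A3}, the system relaxes to the uniform distribution. After centering at this distribution and waiting for a fixed time, the hierarchy is in the regime of small data treated in \cite{HP}, where it is coercive uniformly in the level.

\begin{theorem}[Uniformity in time]
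\label{thm:Uniform}
Let $K$ fulfill \eqref{A1} and \eqref{A3}, and let $f_0 \in H^1(\T^d)$ be a probability density. Then, \eqref{eq:Main} holds with the supremum taken over all $t \ge 0$.
\end{theorem}

\begin{proof}
Let $a > 0$ and $L = \lceil a \log N \rceil$. It suffices to show that, for large $R$ and every fixed $k$,
\begin{equation}
\label{eq:Goal}
    \sup_{t \ge 0} \left( \|E_k(t)\|_{-1/2}^2 + \int_t^{t+1} \|E_k\|_{1/2}^2 \dd t' \right) \le C N^{-a}.
\end{equation}
Indeed, the kernel in \eqref{eq:Duhamel} decays exponentially and the formal coefficients are bounded in time, so the proof of Theorem~\ref{thm:Finite} then applies on $[0,\infty)$.

\textit{Centered hierarchy.} Let $P_k$ be the orthogonal projection onto the functions with mean zero in each of the $k$ variables, and set $U_k = P_k E_k$. By \eqref{eq:Marginals}, the $F_k^{[r]}$ are the asymptotic coefficients of the true marginals. They therefore inherit the relation $\int F_{k+1} \dd x_{k+1} = F_k$, and so do the $E_k$, with $E_0 = 0$. It follows that
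\begin{equation}
\label{eq:Hoeffding}
    E_k = \sum_{I \subset \{1, \dots, k\}} U_{|I|}(x_I), \qquad U_0 = 0.
\end{equation}
We insert this into \eqref{eq:Error} and apply $P_k$. By \eqref{A3}, $B^{(i)}$ annihilates functions that are independent of $x_i$ or of the last variable, and $S^{(ij)}$ annihilates functions that are independent of $x_i$. Hence,
\[
    \partial_t U_k - \Delta U_k + (1 - k\eps) P_k B_k U_{k+1} + \eps P_k \sum_{i \neq j} S^{(ij)} \left(U_k + U_{k-1}(x_{\{1,\dots,k\} \setminus \{j\}})\right) = P_k \rho_k.
\]
On the range of $P_k$, we have $-\Delta \ge A_k/2$. Now let $e_k = \|U_k\|_{-1/2}^2$ and $d_k = \|U_k\|_{1/2}^2$. Testing in $H^{-1/2}$ gives
\[
    e_k' + \tfrac12 d_k \le c_4 \left(\|B_k U_{k+1}\|_{-3/2}^2 + \eps^2 k^4 (d_k + d_{k-1}) + \|\rho_k\|_{-3/2}^2\right).
\]
Choose $\Theta = \max(1, 8c_4c_B)$, and set $\mathcal{E} = \sum_{k \le L}\Theta^k e_k$ and $\mathcal{D} = \sum_{k \le L}\Theta^k d_k \ge \mathcal{E}$. By \eqref{eq:Bk}, for large $N$,
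\begin{equation}
\label{eq:Coercive}
    \mathcal{E}' + \tfrac14 \mathcal{D} \le c_4 \Theta^L \|B_L U_{L+1}\|_{-3/2}^2 + c_4 \sum_{k \le L} \Theta^k \|\rho_k\|_{-3/2}^2.
\end{equation}
By \eqref{eq:Rough}, the last sum is at most $CN^{-a}$ if $R$ is large.

\textit{Truncation term.} Define $\eta > 0$ by $\Theta \eta^{2/3} M^{1/3} = e^{-2}$. We claim that there is a time $T_0$, independent of $R$ and $N$, such that
\begin{equation}
\label{eq:Small}
    \|U_k(t)\|_0^2 \le C_R \eta^k \quad\text{for } t \ge T_0 \text{ and } k \le L + 1.
\end{equation}
Take an integer $q \ge e/\eta$. The orthogonal decomposition \eqref{eq:Hoeffding}, applied to $F_{qk}$, and the bound \eqref{eq:AprioriUniform} give, as soon as $Cqe^{-ct} \le 1$,
\[
    q^k \|P_k F_k\|_0^2 \le \binom{qk}{k} \|P_k F_k\|_0^2 \le \|F_{qk}\|_0^2 \le e^k.
\]
In each of the at most $C_R k^{2R}$ terms of $P_k \widetilde F_k$, at least $k - 2R$ factors equal $f - 1$. By Lemma~\ref{lem:MeanField}, $\|f(t) - 1\|_0 \le \sqrt\eta/2$ for large $t$. This proves \eqref{eq:Small}.

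We combine \eqref{eq:Bk}, \eqref{eq:Rough}, and \eqref{eq:Small} with $\|U\|_{1/4}^2 \le \|U\|_0^{4/3}\|U\|_{3/4}^{2/3}$. For $t \ge T_0$, this yields
\[
    \int_t^{t+1} \Theta^L \|B_L U_{L+1}\|_{-3/2}^2 \dd t' \le C_R L \left(\Theta \eta^{2/3} M^{1/3}\right)^L \le C_R N^{-a}.
\]

\textit{Conclusion.} Proposition~\ref{prop:Stability}, used on $[0, T_0 + 1]$ with a larger exponent, gives \eqref{eq:Goal} for $t \le T_0$ as well as $\mathcal{E}(T_0) \le N^{-a}$, provided $R$ is large. Integrating \eqref{eq:Coercive}, we find $\mathcal{E}(t) + \int_t^{t+1}\mathcal{D} \dd t' \le CN^{-a}$ for all $t \ge T_0$. In view of \eqref{eq:Hoeffding}, this implies \eqref{eq:Goal}.
\end{proof}

The theorems also bound all cumulants of the empirical measure, for test functions without any smoothness.

\begin{corollary}[Fluctuations]
\label{cor:Fluctuations}
Under the assumptions of Theorem~\ref{thm:Finite}, let $\phi$ be bounded and measurable, and let $m \ge 2$. The $m$-th cumulant of $N^{-1/2}\sum_i \phi(X_i(t))$ is $\mathcal{O}(N^{1-m/2})$, uniformly for $t \le T$. Under \eqref{A3}, the bound is uniform for $t \ge 0$.
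\end{corollary}

\begin{proof}
By multilinearity, it suffices to show that a joint cumulant of the $\phi(X_i)$ involving exactly $\ell$ different particles is $\mathcal{O}(N^{1-\ell})$. Such a cumulant is a derivative at zero, in all of $z_1, \dots, z_\ell$, of $\log \mathbb{E}\prod_{i \le \ell} e^{z_i\phi(X_i)}$. Insert \eqref{eq:Cluster} and factor out the one-particle terms. What remains is a sum over families of disjoint sets $I$ with $|I| \ge 2$. Each $I$ carries an analytic weight of size $\mathcal{O}(N^{1-|I|})$ that vanishes if $z_i = 0$ for some $i \in I$. The logarithm of this sum is, as a formal series, a sum over connected families. For $\ell \ge 2$, only finitely many contribute to the derivative, and they cover $\{1, \dots, \ell\}$. Each of them satisfies $\sum_I (|I| - 1) \ge \ell - 1$.
\end{proof}

\subsection{Scope of the Results}
The orders in \eqref{eq:Main} are the same as for bounded forces. They are exact whenever $g_m^{[0]}$ does not vanish, since \eqref{eq:Main} with $n = 1$ identifies $g_m^{[0]}$ as the limit of $N^{m-1}G_m$. For example, $g_2^{[0]}$ solves the Bogolyubov equation
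\[
    \partial_t g - \Delta g + L_2 g = B_2 f^{\otimes 3} - S_2 f^{\otimes 2}, \qquad g(0) = 0,
\]
with the linearized mean-field operator $L_2$ of Appendix~\ref{app:Formal}.

Neither $c_K$ nor $f_0 - 1$ is required to be small, and $f_0$ may vanish on open sets. On the other hand, we do not track the dependence of the constants on $m$ and $n$, and we make no claim that the series in $1/N$ converges. For bounded forces, \cite{HCR} gives more precise information on the dependence on the number of variables.

\subsection{Examples of Forces}

\subsubsection{Viscous vortices}
Let $d = 2$, and let $\Gamma$ be the Green function with $-\Delta\Gamma = \delta_0 - 1$. The Biot--Savart force $K = \beta\nabla^\perp\Gamma$ fulfills \eqref{A1} and \eqref{A3} for every $\beta \in \mathbb{R}$, and \eqref{eq:MeanField} is the Navier--Stokes equation in vorticity form. Thus, Theorem~\ref{thm:Uniform} applies at every positive viscosity.

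\subsubsection{Coulomb and logarithmic gases}
For $d = 2$ and $\beta > 0$, the repulsive force $K = -\beta\nabla\Gamma$ has divergence $\beta(\delta_0 - 1) \ge -\beta$. Hence, \eqref{A1} and \eqref{A2} hold, and Theorem~\ref{thm:Finite} applies at every positive temperature. The same is true in any dimension $d \ge 2$ for periodic forces that equal $\beta x/|x|^2$ near the origin and are smooth elsewhere. For $d \ge 3$, Hardy's inequality also allows small negative $\beta$.

\subsubsection{Bounded perturbations}
A bounded force fulfills \eqref{A2} with an arbitrarily small constant in place of $1/2$, since $|\langle \Div K, \phi^2\rangle| \le 2\|K\|_{L^\infty}\|\phi\|_{L^2}\|\nabla\phi\|_{L^2}$. Theorem~\ref{thm:Finite} therefore covers every sum of a Biot--Savart force, a repulsive Coulomb force, and a bounded force in the plane.

\section{Conclusion}
\label{sec:Conclusion}
We proved the optimal size of all correlation functions, together with their complete expansions, for Brownian particles whose force has a singularity of order $|x|^{-1}$ and a divergence bounded from below in the sense of \eqref{A2}. The estimates hold on all bounded time intervals, and uniformly in time for divergence-free forces. The bound on the Carleman coupling, being uniform in the level, converts an exponential a priori bound on the marginals into errors smaller than any power of $1/N$.

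Several cases are not covered. The attractive Coulomb force in the plane violates \eqref{A2}. This assumption is used only in Lemma~\ref{lem:MeanField} and Proposition~\ref{prop:Apriori}, so an extension would mainly require a substitute for the latter. The three-dimensional Coulomb force violates \eqref{A1}. In that case, the short-distance factor $\exp(-1/(N|x|))$ suggests that an expansion to all orders fails, although \eqref{eq:Prediction} may persist. Finally, our a priori bound relies on diffusion in the position variable and does not apply to second-order dynamics.

\appendix

\section{Proofs of Lemmas~\ref{lem:MeanField} and \ref{lem:Operators}}
\label{app:Lemmas}
Since $d \ge 2$, the fractional Hardy inequality
\begin{equation}
\label{eq:Hardy}
    \big\| |x|^{-\sigma} \phi \big\|_{L^2(\T^d)} \le C_\sigma \|\phi\|_{H^\sigma(\T^d)}
\end{equation}
holds for $0 \le \sigma < 1$. Writing $|x|^{-1} = |x|^{-3/4}|x|^{-1/4}$, where the first factor is in $L^2$, we see that \eqref{A1} implies $K \in H^{-1/4}$.

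\begin{proof}[Proof of Lemma~\ref{lem:Operators}]
Applying \eqref{eq:Hardy} in the variable $x_i$, with exponents $s$ and $1 - s$, gives
\[
    |\langle S^{(ij)} g, \chi \rangle| \le c_K \int \frac{|g|}{|x_i - x_j|^{s}} \, \frac{|\nabla_{x_i}\chi|}{|x_i - x_j|^{1-s}} \le C_s \|g\|_s \|\chi\|_{2-s}.
\]
This is the first bound in \eqref{eq:Elementary}. Next, let $b_i = \int K(x_i - y) h(x, y) \dd y$. Since $K \in H^{-1/4}$,
\[
    \|b_i\|_0 \le C \|h\|_{L^2_x H^{1/4}_y} \le C\|h\|_{1/4},
\]
which gives the second bound.

Now let $h$ be symmetric, and write $\omega_l = 1 + 4\pi^2|\xi_l|^2$ for $\xi \in (\mathbb{Z}^d)^{k+1}$. By symmetry and concavity,
\[
    \|h\|_{L^2_x H^{1/4}_y}^2 = \sum_\xi |\hat h(\xi)|^2 \, \frac{1}{k+1}\sum_{l=1}^{k+1} \omega_l^{1/4} \le (k+1)^{-1/4} \|h\|_{1/4}^2.
\]
The Cauchy--Schwarz inequality gives $\|\sum_i \Div_{x_i} b_i\|_{-1}^2 \le \sum_i \|b_i\|_0^2$. Using $A_k \ge k$, we conclude that
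\[
    \|B_k h\|_{-3/2}^2 \le k^{-1/2} \sum_{i=1}^k \|b_i\|_0^2 \le c_B\, k^{1/4} \|h\|_{1/4}^2.
\]
Both \eqref{eq:Bk} and \eqref{eq:BkSmall} follow, the latter from Young's inequality and
\[
    k^{1/4}\|h\|_{1/4}^2 \le \big(\|h\|_{1/2}^2\big)^{3/4} \big(k\|h\|_{-1/2}^2\big)^{1/4}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:MeanField}]
We have $\|K * h\|_{L^\infty} \le C\|h\|_{1/4}$, and therefore
\begin{equation}
\label{eq:Bilinear}
    \|\Div(g\, (K * h))\|_{-1} \le C \|g\|_0 \|h\|_{1/4}.
\end{equation}
The heat semigroup maps $H^{-1}$ to $H^s$ with norm $\mathcal{O}(t^{-(1+s)/2})$ near $t = 0$, which is integrable. A fixed-point argument thus gives a unique local solution in $H^s$. Its drift $K * f$ is bounded, so $f$ remains a probability density and satisfies the energy identity. Averaging \eqref{A2} over translations with respect to $f$ yields
\[
    \frac{\mathrm{d}}{\mathrm{d}t}\|f\|_0^2 + \frac32\|\nabla f\|_0^2 \le \lambda\|f\|_0^2.
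\]
With this bound, \eqref{eq:Bilinear} is linear in $\|f\|_s$, and the singular Gronwall inequality shows that the solution is global.

Under \eqref{A3}, the energy identity implies that $\|f - 1\|_0$ decays exponentially. The nonlinear term equals $\Div((f-1)\,K * (f-1))$, and the heat semigroup decays exponentially on functions with mean zero. Duhamel's formula and \eqref{eq:Bilinear} then give $\|f - 1\|_s \to 0$.
\end{proof}

\section{Proof of Proposition~\ref{prop:Formal}}
\label{app:Formal}
For a symmetric function $g$ of $m$ variables and a test function $\phi$ on $\T^d$, set $g[\phi] = \frac{1}{m!}\int g\,\phi^{\otimes m}$. By polarization, this polynomial determines $g$. We work with formal series in $\phi$ and $\eps$. Subscripts $x$ and $y$ denote functional derivatives with respect to $\phi(x)$ and $\phi(y)$, the operator $\mathcal{N}$ multiplies each homogeneous term by its degree in $\phi$, and $\kappa(x,y) = \nabla\phi(x)\cdot K(x-y)$.

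For $Z = 1 + \sum_k F_k[\phi]$, the hierarchy \eqref{eq:Hierarchy} reads
\[
    \partial_t Z = \int \Delta\phi\, Z_x + \eps \iint \phi(y)\,\kappa\, Z_{xy} + (1 - \eps\mathcal{N}) \iint \kappa\, Z_{xy}.
\]
The relation \eqref{eq:FormalSeries} means that $Z(\phi) = \exp(\eps^{-1} w(\eps\phi))$, where $w = \sum_{m,r}\eps^r g_m^{[r]}[\phi]$. We substitute this, divide by $Z$, and rename $\eps\phi$ as $\phi$. The result is the equivalent equation
\begin{equation}
\label{eq:Generating}
    \partial_t w = \int \Delta\phi\, w_x + \iint \phi(y)\,\kappa\,(w_x w_y + \eps w_{xy}) + (1 - \mathcal{N}w - \eps\mathcal{N})\, Q,
\end{equation}
where $Q = \iint \kappa\,(w_x w_y + \eps w_{xy})$ and $w(0) = \int f_0\phi$. It contains no negative powers of $\eps$.

Consider the terms of \eqref{eq:Generating} of degree $r$ in $\eps$ and degree $m$ in $\phi$. For $(r,m) = (0,1)$, they form the mean-field equation, so $g_1^{[0]} = f$. For every other pair, $g = g_m^{[r]}$ has to solve
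\begin{equation}
\label{eq:Linearized}
    \partial_t g - \Delta g + L_m g = \sigma_m^{[r]}, \qquad g(0) = 0,
\end{equation}
where
\[
    L_m g = \sum_{i=1}^m \Div_{x_i}\left((K * f)(x_i)\, g + f(x_i) \int K(x_i - y)\, g|_{x_i = y} \dd y\right).
\]
The source $\sigma_m^{[r]}$ is a finite linear combination of terms in which a single operator $S^{(ij)}$ or $B^{(i)}$ acts on a tensor product of at most three coefficients $g_{m'}^{[r']}$. Each of these has either $r' < r$, or $r' = r$ and $m' < m$. We can therefore argue by induction on $r$ and, for fixed $r$, on $m$.

Suppose that the preceding coefficients belong to $C([0,\infty);H^{s'})$ for all $s' < 1$. Then, so do their tensor products, and \eqref{eq:Elementary} gives $\sigma_m^{[r]} \in C([0,\infty);H^{s'-2})$ for all $s' < 1$. Fix $1/4 \le s < s' < 1$. The operator $L_m$ consists of operators $B^{(i)}$ applied to tensor products of $f$ and $g$, so
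\[
    \|L_m g\|_{-1} \le C_m \|f\|_s \|g\|_s.
\]
The norms of the heat semigroup from $H^{-1}$ and from $H^{s'-2}$ to $H^s$ are both integrable at $t = 0$. Hence, \eqref{eq:Linearized} has a unique solution in $C([0,\infty);H^s)$, and this solution is symmetric. As $s < 1$ is arbitrary, the induction closes.

Under \eqref{A3}, we may replace $f$ by $f - 1$ in $L_m$. By Lemma~\ref{lem:MeanField}, the norm of $L_m$ from $H^s$ to $H^{-1}$ then tends to zero as $t \to \infty$. All terms in \eqref{eq:Linearized} other than $\partial_t g$ are divergences, so $g$ has integral zero, and the heat semigroup decays exponentially on such functions. If the preceding coefficients are bounded uniformly in time, Duhamel's formula shows the same for $g$. \qed

\end{document}
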